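\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\NN}{\mathcal N}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Formation of current sheets for the 3D incompressible viscous non-resistive MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Parker and Moffatt predicted that a smooth magnetic field in a viscous, perfectly conducting fluid can relax to an equilibrium with tangential discontinuities. We prove that this happens for the unforced three dimensional incompressible equations. On the torus, there are trigonometric polynomials arbitrarily close to a uniform field which, with the fluid initially at rest, generate global smooth solutions converging strongly to equilibria with current sheets. More generally, we add an arbitrary smooth axial field to a planar equilibrium with a Morse flux function, compute the jump of the limit across each separatrix, and determine the rate of convergence up to logarithms. The discontinuous limit can be force-free. For line-tied fields with a bald point, sheets form for generic shear, at the sharp rate $t^{-1/4}$. Finally, we construct solutions without symmetry: every mean-zero velocity with a global Navier--Stokes evolution can be paired with a weak magnetic field so that the solution is global and forms a current sheet.
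\end{abstract}

\tableofcontents

\section{Introduction}
In a perfectly conducting fluid the magnetic field lines move with the particles. If the fluid is also viscous, it loses energy as long as it deforms, while the topology of the field cannot change. The model for this process is the incompressible viscous non-resistive magnetohydrodynamic (MHD) system
\begin{equation}\label{MHD}
\begin{cases}
\p_tu+u\cdot\na u-\Delta u+\na p=b\cdot\na b,\\
\p_tb+u\cdot\na b=b\cdot\na u,\\
\diver u=\diver b=0,\\
(u,b)|_{t=0}=(u_0,b_0),
\end{cases}
\qquad x\in\Omega\times\T .
\end{equation}
Here $u$ is the velocity, $b$ the magnetic field, $p$ the total pressure and $\T=\R/2\pi\mathbb Z$. The cross-section $\Omega$ is either $\T^2$ or a smooth bounded planar domain. In the latter case $u=0$ on the wall.

Arnold \cite{Ar} and Moffatt \cite{Mo} proposed to obtain magnetostatic equilibria, or equivalently steady Euler flows, as limits of $b(t)$ when $t\to\infty$. A central prediction of this theory, made by Parker \cite{Pa} and Moffatt \cite{Mo}, is that the limit may be discontinuous although $b(t)$ is smooth at every finite time. The current $\curl b$ then concentrates on surfaces, called current sheets. This prediction underlies Parker's theory of coronal heating; see \cite{PH} for a review of the long debate on it. For sheared planar fields, static arguments of Zwingmann, Schindler and Birn \cite{ZSB}, Low and Wolfson \cite{LW} and Vekstein and Priest \cite{VP} locate the sheets on the separatrices.

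The known convergence theorems for \eqref{MHD} produce regular limits. For perturbations of a uniform field we refer to \cite{LXZ,AZ,TW}. Cai, Han and Zhao \cite{CHZ} treated non-vanishing shear fields in two dimensions. Ciampa and Luc\`a \cite{CL} showed that each small regular equilibrium on $\T^3$ attracts an infinite dimensional family of solutions. In the opposite direction, Enciso and Peralta-Salas \cite{EP} found fields which are not topologically equivalent to any regular equilibrium. Such an obstruction does not say whether the solution is global or whether it converges.

The closest results concern a different model, in which the momentum equation is replaced by Darcy's law. Beekie, Friedlander and Vicol \cite{BFV} used solutions independent of $x_3$, with a steady planar part, to exhibit unbounded growth of the current. For solutions of this type with periodic planar orbits, Mohammadkhani and Nguyen \cite{MN} proved relaxation in $L^p$. In that model the third component solves a separate heat equation on each field line. In \eqref{MHD}, viscosity couples the lines and resists precisely the slip which a sheet requires.

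As far as we know, no smooth solution of \eqref{MHD} has been shown in the literature to converge to an equilibrium with an interior tangential discontinuity. In this paper we give such solutions, with periodic and with line-tied boundary conditions, and with and without symmetry.

\subsection{Reformulation of the problem}
A bounded field $b_\infty$ is an \emph{equilibrium} if $\diver b_\infty=0$ and $\diver(b_\infty\otimes b_\infty)$ is a gradient, in the sense of distributions. It is \emph{force-free} if moreover $\diver(b_\infty\otimes b_\infty)=\frac12\na|b_\infty|^2$. We say that it has a \emph{current sheet} on a smooth interior surface if $b_\infty\in BV$ and its two traces differ on a part of the surface of positive area.

Let $h$ be a smooth planar equilibrium, that is, $\diver h=0$ and $h\cdot\na h=\na\Pi$ in $\Omega$. Put $Z=h\cdot\na$. For functions $w,\theta$ of $(t,x_1,x_2)$, the fields
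\begin{equation}\label{ansatz}
u=(0,0,w),\qquad b=(h,\theta),\qquad p=\Pi
\end{equation}
solve \eqref{MHD} if and only if
\begin{equation}\label{red}
\p_tw-\Delta w=Z\theta,\qquad \p_t\theta=Zw,\qquad (w,\theta)|_{t=0}=(w_0,\theta_0).
\end{equation}
This exact reduction is classical; see for instance \cite{CM}.

Suppose that $h=\na^\perp\psi=(-\p_2\psi,\p_1\psi)$. Let $\Gamma$ be a field line of $h$ which is closed or joins two points of the wall, and let $\mathrm d\tau$ be arc length divided by $|h|$. By \eqref{red}, $\int_\Gamma\theta\dd\tau$ is conserved. The candidate for the limit is therefore
\begin{equation}\label{limit}
b_\infty=(h,\theta_\infty),\qquad
\theta_\infty|_\Gamma=\frac1{T(\Gamma)}\int_\Gamma\theta_0\dd\tau,\qquad T(\Gamma)=\int_\Gamma\mathrm d\tau .
\end{equation}

Now let $\psi$ be a Morse function on $\T^2$. The components of its level sets which contain saddles form a finite graph $\Sigma$, whose edges are the separatrices. Fix an edge $e$ with a unit normal $n$, and let $+$ denote the side into which $n$ points. The closed field lines which approach $e$ from the side $\pm$ converge to a closed path in $\Sigma$. Let $P_1,\dots,P_l$ be the saddles on this path, listed once for each passage. We set
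\begin{equation}\label{mpm}
m_\pm(e)=\frac{\sum_i\lambda_i^{-1}\theta_0(P_i)}{\sum_i\lambda_i^{-1}},\qquad
\lambda_i=|\det\na^2\psi(P_i)|^{1/2}.
\end{equation}

\subsection{Main results and key ideas}
Our first result requires no smallness.

\begin{theorem}\label{th1}
Let $\psi\in C^\infty(\T^2)$ be a Morse function such that $h=\na^\perp\psi$ is a planar equilibrium. Let $w_0,\theta_0\in C^\infty(\T^2)$ with $\int w_0\dd x=0$. Then \eqref{MHD} has a unique global smooth solution with $u_0=(0,0,w_0)$ and $b_0=(h,\theta_0)$, and the following statements hold.
\begin{enumerate}
\item[(i)] For $t\ge2$,
\[
\|u(t)\|_{L^2}+\|b(t)-b_\infty\|_{L^2}\le Ct^{-1/4}\log t .
\]
Moreover, $(w,\theta)\to(0,\theta_\infty)$ in $C^\infty$ on compact sets which avoid $\Sigma$ and the local extrema of $\psi$.
\item[(ii)] The field $b_\infty$ is an equilibrium in $BV(\T^3)$. The traces of $\theta_\infty$ on an edge $e$ are $m_\pm(e)$, and the singular part of $\curl b_\infty$ is
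\[
\sum_e\big(m_+(e)-m_-(e)\big)\,(n\times e_3)\,\mathcal H^2|_{e\times\T}.
\]
Thus a current sheet forms if and only if $m_+(e)\ne m_-(e)$ for some $e$.
\item[(iii)] In that case, for $1<q\le\infty$ and all large $t$,
\[
\|b(t)-b_\infty\|_{L^2}\ge\frac{c\,t^{-1/4}}{\log t},\qquad
\|\curl b(t)\|_{L^q}\ge c\Big(\frac{t^{1/2}}{\log^2t}\Big)^{1-1/q}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega=\T^2$ and $u_0=0$.
\begin{enumerate}
\item[(i)] For every $\eps>0$, the solution with
\[
b_0=e_3+\eps\big(-2\sin2x_1\cos2x_2,\ 2\cos2x_1\sin2x_2,\ \cos x_1\big)
\]
is global and smooth. It converges in $L^2$ to an equilibrium whose third component jumps by $\eps$ across the planes $x_1=\pm\pi/2$.
\item[(ii)] There is a smooth field $b_0$ without zeros for which the solution is global and smooth and converges in $L^2$ to a force-free equilibrium with a current sheet.
\end{enumerate}
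\end{corollary}

The next theorem leaves the class \eqref{ansatz}. Define the smooth periodic function
\begin{equation}\label{xi}
\xi(y)=\exp(-1/\sin y)\quad\text{for }0<y<\pi,\qquad \xi(y)=0\quad\text{for }\pi\le y\le2\pi .
\end{equation}

\begin{theorem}\label{th2}
There is an absolute constant $A$ with the following property. Let $k\ge3$ be an integer, and let $u_0\in H^k(\T^3)$ be divergence free with zero mean. Assume that the Navier--Stokes equations have a solution $U\in C([0,\infty);H^k)$ with $U(0)=u_0$. Then for every sufficiently small $\eps>0$ there is a divergence free field $b_0$ without zeros, with $\|b_0\|_{H^k}\le C\eps$, such that \eqref{MHD} has a global solution $(u,b)\in C([0,\infty);H^k)$ and
\begin{equation}\label{lim2}
u(t)\to0,\qquad b(t)\to\eps\big(\xi(x_2),\ 0,\ A+\mathbf 1_{[\pi,2\pi]}(x_2)\cos x_1\big)\qquad\text{in }L^2(\T^3).
\end{equation}
The limit is an equilibrium with current sheets on the planes $x_2=0$ and $x_2=\pi$.
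\end{theorem}

The assumption on $U$ holds, for example, for all small $u_0$. In particular, the solution need not have any symmetry.

Our last result concerns fields anchored in a wall. We call $P\in\p\Omega$ a \emph{bald point} if $h(P)$ is tangent to $\p\Omega$ and the field line through $P$ continues into $\Omega$ in both directions, along arcs $\Gamma_1,\Gamma_2\subset\Omega$ whose other ends meet $\p\Omega$ transversally. We write $T_i=T(\Gamma_i)$ and $m_i=T_i^{-1}\int_{\Gamma_i}\theta_0\dd\tau$.

\begin{theorem}\label{th3}
Let $\Omega$ be smooth and bounded, and let $h=\na^\perp\psi$ be a planar equilibrium with $\psi\in C^\infty(\overline\Omega)$. Assume that $\psi|_{\p\Omega}$ is a Morse function and that $Z\Phi>0$ on $\overline\Omega$ for some $\Phi\in C^\infty(\overline\Omega)$. For $w_0,\theta_0\in C_c^\infty(\Omega)$, the solution of \eqref{MHD} with $u_0=(0,0,w_0)$ and $b_0=(h,\theta_0)$ is global and smooth, $b_\infty$ is an equilibrium in $BV$, and
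\[
\|u(t)\|_{L^2}+\|b(t)-b_\infty\|_{L^2}\le Ct^{-1/4}\qquad\text{for }t\ge1.
\]
If $P$ is a bald point, then $b_\infty$ has current sheets on $\Gamma_1\times\T$ and $\Gamma_2\times\T$ if and only if $m_1\ne m_2$. In that case, for $1<q\le\infty$ and all large $t$,
\[
\|b(t)-b_\infty\|_{L^2}\ge ct^{-1/4},\qquad \|\curl b(t)\|_{L^q}\ge ct^{\frac12(1-\frac1q)}.
\]
\end{theorem}

An example is $h=e_1$ in the annulus $1<|x|<2$, with $P=(0,\pm1)$. The condition $m_1\ne m_2$ excludes only a hyperplane of shears $\theta_0$.

\begin{remark}
These theorems show that current sheets do form from smooth data. They do not prove Parker's stronger hypothesis that sheets form for almost every braiding of a uniform field between two plates. All our limits are independent of $x_3$, and we do not claim stability under arbitrary three dimensional perturbations. The purely planar collapse of an X-point is also not covered.
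\end{remark}

We now describe the proofs. The limit is discontinuous because neighboring points on opposite sides of a separatrix lie on field lines with different itineraries. To show that it is reached, we use a corrector $\zeta$ which solves
\begin{equation}\label{corr}
Z\zeta=\theta_0-\theta_\infty .
\end{equation}
A corrector of this kind, obtained by integrating along the field lines and then added to the displacement, is used for shear fields in \cite{CHZ}, where it is regular. Here $\zeta$ jumps, and may be unbounded, at the separatrices. We cut it off with a function of $\psi$, which commutes with $Z$. A cut-off at distance $\delta$ leaves an error of squared norm about $\delta$ and has Dirichlet integral about $\delta^{-1}$. The energy at time $t$ is then bounded by $\delta+(t\delta)^{-1}$, up to logarithms, and we choose $\delta=t^{-1/2}$.

For Theorem \ref{th2} we perturb a solution $(u_*,b_*)$ which forms a sheet. Following the Lyapunov--Perron method, applied to regular equilibria in \cite{CL}, we solve the momentum equation forward in time and the induction equation backward from $t=\infty$. The new difficulty is that $\na b_*$ is unbounded in time, so the linear terms are not small. At positive Sobolev orders we absorb this growth by lowering the exponential weight with each derivative. At the lowest order there is no weight to spare. There we write the linearized Lorentz force in terms of a volume-preserving displacement $Y$, as
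\[
(b_*\cdot\na)^2Y-Y\cdot\na(b_*\cdot\na b_*).
\]
Its $H^{-1}$ norm involves no derivative of $b_*$ across the sheet. It does involve $\sup_t\|b_*\|_{L^\infty}$, which we control by a resolvent estimate.

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2$, and $f\lesssim g$ for $f\le Cg$. Constants never depend on $t$ or $\delta$. Vector fields are identified with derivations, so that $[u,b]=u\cdot\na b-b\cdot\na u$.

Section \ref{s2} studies the field-line averages and the corrector. Sections \ref{s3} and \ref{s4} contain the estimates for \eqref{red}, and Section \ref{s5} those for three dimensional perturbations. The results on the torus are proved in Section \ref{s6}, and Theorem \ref{th3} in Section \ref{s7}. The resolvent estimate is in Appendix \ref{app}.

\section{Geometric identities and the corrector}\label{s2}
In this section $\psi$ is a Morse function on $\T^2$. Let $d(c)$ be the distance from $c$ to the set of critical values of $\psi$; we also write $d$ for $d(\psi)$. The set $\{d>0\}$ is a finite union of annuli. Each annulus is foliated by closed lines $\Gamma_c\subset\{\psi=c\}$, where $c$ runs between two consecutive critical values. On it we have $\mathrm dx=\mathrm d\tau\dd c$. For smooth $f$ we put
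\[
I_f(c)=\int_{\Gamma_c}f\dd\tau,\qquad T=I_1,\qquad m=I_{\theta_0}/T,
\]
so that $\theta_\infty=m(\psi)$. Expansions such as the following are standard in averaging theory \cite{FW}. We include the proof.

\begin{lemma}\label{l-av}
Let $c_0$ be an endpoint of the interval of an annulus, and let $r=|c-c_0|$. Put $\alpha_f=\sum_i\lambda_i^{-1}f(P_i)$, where the sum, possibly empty, runs over the saddle passages of $\Gamma_c$ as $r\to0$. Then
\begin{equation}\label{asy}
I_f=\alpha_f\log\frac1r+O(1),\qquad
\frac{\mathrm dI_f}{\mathrm dr}=-\frac{\alpha_f}r+O(r^{-1/2}),\qquad
\int_{\Gamma_c}\frac{\mathrm d\tau}{|\na\psi|^2}\lesssim\frac1r .
\end{equation}
The lengths of the $\Gamma_c$ are bounded, $m'$ is integrable, and $T|m'|\lesssim1/d$. If $\alpha_1>0$, then $m\to\alpha_{\theta_0}/\alpha_1$ as $r\to0$.
\end{lemma}

\begin{proof}
Near a saddle $P_i$ choose Morse coordinates $|x|,|y|\le\rho$ in which $\psi-c_0=\pm xy$. The area element is $\mu\dd x\dd y$ with $\mu(0)=\lambda_i^{-1}$. After reflections, a passage is the arc $xy=r$, $r/\rho\le x\le\rho$, on which $\mathrm d\tau=\mu\dd x/x$. With $G=f\mu$, its contribution to $I_f$ is
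\[
J(r)=\int_{r/\rho}^\rho G\Big(x,\frac rx\Big)\frac{\mathrm dx}x=G(0)\log\frac1r+O(1).
\]
Differentiating and substituting $y=r/x$, we get
\[
rJ'(r)=-G\Big(\frac r\rho,\rho\Big)+\int_{r/\rho}^\rho(\p_yG)\Big(\frac ry,y\Big)\dd y=-G(0)+O\Big(r\log\frac1r\Big).
\]
The contribution of the passage to the last integral in \eqref{asy} is at most $C\int_0^\infty x(x^4+r^2)^{-1}\dd x\lesssim1/r$.

Near an extremum we take $\psi-c_0=\pm(x^2+y^2)$. Then $I_f=\frac12\int_0^{2\pi}G(\sqrt r\cos\varphi,\sqrt r\sin\varphi)\dd\varphi$ and $|\na\psi|^2\gtrsim r$. The arcs outside the Morse charts contribute smooth functions of $r\ge0$. This proves \eqref{asy}. It also shows that the lengths are bounded and that $T\gtrsim1$.

If $\alpha_1=0$, then $m'=O(r^{-1/2})$. If $\alpha_1>0$, the terms of order $r^{-1}\log r$ cancel in $I_{\theta_0}'T-I_{\theta_0}T'$, and hence $m'=O(r^{-1}\log^{-2}r)$. The remaining statements follow.
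\end{proof}

\begin{lemma}\label{l-BV}
The function $\theta_\infty$ is bounded, belongs to $BV(\T^2)$, and satisfies $Z\theta_\infty=0$ in distributions. Its traces on an edge $e$ are $m_\pm(e)$. The singular part of its gradient is $\sum_e(m_+(e)-m_-(e))\,n\,\mathcal H^1|_e$.
\end{lemma}

\begin{proof}
Clearly $|\theta_\infty|\le\|\theta_0\|_{L^\infty}$. Outside $\Sigma$ and the extrema, every point lies on a regular closed line, so $\theta_\infty$ is smooth there. Its gradient is integrable on this set, by the coarea formula and Lemma \ref{l-av}. The same lemma identifies the one-sided limits on $e$. Integration by parts on the complement of $\Sigma$ gives the formula for the gradient. The finitely many critical points do not contribute, because $\theta_\infty$ is bounded. Finally, $Z\theta_\infty=0$ off $\Sigma$ and $h\cdot n=0$ on $\Sigma$.
\end{proof}

\begin{lemma}\label{l-corr}
For small $\delta>0$ there is $\phi_\delta\in C^\infty(\T^2)$ such that
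\[
\|\theta_0-\theta_\infty-Z\phi_\delta\|^2\lesssim\delta|\log\delta|,\qquad
\|\na\phi_\delta\|^2\lesssim\delta^{-1}|\log\delta|^2 .
\]
\end{lemma}

\begin{proof}
Let $N=|\na\psi|^{-2}\na\psi$. Since $Z\psi=0$ and $N\psi=1$, in local coordinates $(\tau,c)$ we have $Z=\p_\tau$ and $N=\p_c+\gamma\p_\tau$ for some function $\gamma$. These coordinates preserve area, so $\diver N=\p_\tau\gamma$ and $[Z,N]=(\diver N)Z$. Therefore
\begin{equation}\label{ZN}
Z(Nf)=\diver\big((Zf)N\big).
\end{equation}

In each annulus fix an integral curve of $N$. It meets every $\Gamma_c$ once. Define $\zeta$ by \eqref{corr}, with $\zeta=0$ on this curve. The right side of \eqref{corr} has zero integral over $\Gamma_c$, so $\zeta$ is single valued and smooth. Also $|\zeta|\lesssim T\lesssim1+|\log d|$.

On the chosen curve $N\zeta=0$. Since $|N|+|\diver N|\lesssim|\na\psi|^{-2}$, it follows from \eqref{ZN} and Lemma \ref{l-av} that
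\[
|N\zeta|\lesssim\int_{\Gamma_c}\frac{\mathrm d\tau}{|\na\psi|^2}+T|m'|\lesssim\frac1d .
\]
Hence $|\na\zeta|^2\lesssim d^{-2}|\na\psi|^2+|\na\psi|^{-2}$, and so $\int_{\Gamma_c}|\na\zeta|^2\dd\tau\lesssim d^{-2}$.

Choose a smooth function $0\le\chi_\delta(c)\le1$ which vanishes for $d\le\delta$, equals $1$ for $d\ge2\delta$, and satisfies $|\chi_\delta'|\lesssim1/\delta$. Set $\phi_\delta=\chi_\delta(\psi)\zeta$. Then $Z\phi_\delta=\chi_\delta(\psi)(\theta_0-\theta_\infty)$. The first estimate holds because $\{d<2\delta\}$ has area $O(\delta|\log\delta|)$. For the second, we use $\int_{\Gamma_c}|\na\psi|^2\dd\tau\lesssim1$ to obtain
\[
\|\na\phi_\delta\|^2\lesssim\int_{d>\delta}\frac{\mathrm dc}{d^2}+\frac{|\log\delta|^2}{\delta^2}\int_{d<2\delta}\mathrm dc\lesssim\frac{|\log\delta|^2}\delta .\qedhere
\]
\end{proof}

\section{Estimate of the axial component: the decay estimate}\label{s3}
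In this section and the next, $h$ is any smooth divergence free field and $(w,\theta)$ is a global smooth solution of \eqref{red}. We assume that $w$ has zero mean if $\Omega=\T^2$, and that $w|_{\p\Omega}=0$ otherwise. In both cases the Poincar\'e inequality applies to $w$. Let $\theta_\infty\in L^2$ satisfy $Z\theta_\infty=0$ in distributions, and put
\[
\tilde\theta=\theta-\theta_\infty,\qquad E(t)=\|w(t)\|^2+\|\tilde\theta(t)\|^2,\qquad W(t)=\int_0^tw(s)\dd s .
\]

\begin{proposition}\label{p-decay}
Let $\phi\in C^\infty(\overline\Omega)$, with $\phi|_{\p\Omega}=0$ if there is a wall. Then
\begin{equation}\label{decay}
tE(t)+\|\na W(t)\|^2\le C\big(E(0)+\|\na\phi\|^2+t\|\theta_0-\theta_\infty-Z\phi\|^2\big),
\end{equation}
where $C$ depends only on $\Omega$.
\end{proposition}

\begin{proof}
Since $(\theta_\infty,Zw)=0$, we have $E'=-2\|\na w\|^2$. Thus $E$ decreases and $\int_0^\infty\|w\|^2\dd t\lesssim E(0)$.

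Put $\eta=\phi+W$ and $R=\theta_0-\theta_\infty-Z\phi$. Then $\p_t\eta=w$ and $\tilde\theta=Z\eta+R$. Testing the first equation of \eqref{red} with $\eta$ gives
\[
\frac{\mathrm d}{\mathrm dt}\Big((w,\eta)+\frac12\|\na\eta\|^2\Big)=\|w\|^2-(\tilde\theta,Z\eta)\le\|w\|^2-\frac12\|\tilde\theta\|^2+\frac12\|R\|^2 .
\]
By the Poincar\'e inequality, $|(w,\eta)|\le\frac14\|\na\eta\|^2+CE(0)$. Integration in time yields
\[
\|\na\eta(t)\|^2+\int_0^tE(s)\dd s\lesssim E(0)+\|\na\phi\|^2+t\|R\|^2 .
\]
The integral is at least $tE(t)$, and $W=\eta-\phi$. This proves \eqref{decay}.
\end{proof}

When the limit has a jump, upper bounds imply lower bounds.

\begin{lemma}\label{l-low}
Suppose that there is a chart $(\tau,c)\in[-\rho,\rho]^2$ in which $Z=\p_\tau$ and $\theta_\infty=m(c)$, where $m(0+)$ and $m(0-)$ exist and differ. Whenever $\|\tilde\theta(t)\|$ is sufficiently small,
\begin{equation}\label{low}
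\|\na\theta(t)\|_{L^q}\gtrsim\|\tilde\theta(t)\|^{-2(1-1/q)}\quad(1<q\le\infty),\qquad
\|\tilde\theta(t)\|\gtrsim\frac1{1+\|\na W(t)\|}.
\end{equation}
\end{lemma}

\begin{proof}
Write $e_t=\|\tilde\theta(t)\|$. It is positive because $\theta(t)$ is continuous. Fix $\chi\in C_c^\infty(-\rho,\rho)$ with integral one, and set $g(c)=\int\chi(\tau)\theta(t,\tau,c)\dd\tau$. Then $\|g-m\|_{L^2}\lesssim e_t$.

Let $s=Ke_t^2$. Each of the intervals $(-s,0)$ and $(0,s)$ contains a point where $|g-m|\lesssim K^{-1/2}$. Fix $K$ large. For small $e_t$, the values of $g$ at these two points differ by at least half of the jump of $m$. By H\"older's inequality,
\[
\|g'\|_{L^q}\gtrsim e_t^{-2(1-1/q)} .
\]
The first bound follows from $\|g'\|_{L^q}\lesssim\|\na\theta\|_{L^q}$. Since $\theta=\theta_0+\p_\tau W$, we also have $g=\int(\chi\theta_0-\chi'W)\dd\tau$. Hence $\|g'\|_{L^2}\lesssim1+\|\na W\|$, which gives the second bound.
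\end{proof}

\section{Estimate of the axial component: the higher-order estimate}\label{s4}
We now show that no concentration occurs near a regular closed field line. A neighborhood of such a line has smooth coordinates $(s,c)\in(\R/\mathbb Z)\times I$ in which $Z=T(c)^{-1}\p_s$.

\begin{proposition}\label{p-loc}
For every $k$ and every $I'\Subset I$, the functions $w(t)$ and $\theta(t)$ are bounded in $H^k((\R/\mathbb Z)\times I')$, uniformly in $t\ge0$.
\end{proposition}

\begin{proof}
Set $\vartheta=T\theta$, and multiply the first equation of \eqref{red} by $T^2$. In the coordinates $(s,c)$ we obtain
\begin{equation}\label{flat}
T^2\p_tw-\p_i(a^{ij}\p_jw)+a^j\p_jw=\p_s\vartheta,\qquad \p_t\vartheta=\p_sw .
\end{equation}
The coefficients are smooth and independent of time, and $(a^{ij})$ is positive definite. The coupling terms now have constant coefficients. Let $\mathcal X$ be the class of functions which are square integrable on $(0,\infty)\times(\R/\mathbb Z)\times I'$ for all $I'\Subset I$.

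\medskip\noindent\textbf{Step 1: Derivatives across the lines.}
We claim that, for all $j,l\ge0$, the function $\p_t^j\p_c^lw$ and its gradient belong to $\mathcal X$, and $\p_t^j\p_c^l\vartheta$ is bounded in $L^2_{\rm loc}$ uniformly in time. Each $\p_t^j(w,\theta)$ solves \eqref{red}. So the case $l=0$ follows from the energy identity and the Poincar\'e inequality.

For $l\ge1$, apply $\p_c^l$ to \eqref{flat} and test with $\chi^2\p_c^l(w,\vartheta)$, where $\chi=\chi(c)\in C_c^\infty(I)$. The coupling terms cancel. By Young's inequality, for some $c_1>0$,
\begin{align*}
&\frac{\mathrm d}{\mathrm dt}\int\chi^2\big(T^2|\p_c^lw|^2+|\p_c^l\vartheta|^2\big)\dd s\dd c+c_1\int\chi^2|\na\p_c^lw|^2\dd s\dd c\\
&\qquad\le C\sum_{i<l}\int_{\operatorname{supp}\chi}\big(|\na\p_c^iw|^2+|\p_t\p_c^iw|^2\big)\dd s\dd c .
\end{align*}
By induction on $l$, the right side is integrable in time. The same estimate applies to $\p_t^j(w,\vartheta)$. This proves the claim.

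\medskip\noindent\textbf{Step 2: Derivatives along the lines.}
Put $\sigma=\p_s\vartheta$, so that $\p_t\sigma=\p_s^2w$. Solving the first equation of \eqref{flat} for $\p_s^2w$ gives
\begin{equation}\label{ode}
\p_t\sigma+\sigma/a^{11}=F,
\end{equation}
where $F$ is a combination, with smooth coefficients, of $\p_tw$, $\na w$ and $\na\p_cw$.

Suppose that all derivatives of $w$ of order at most $n$ in $s$, and of any order in $t$ and $c$, lie in $\mathcal X$. By Step 1 this holds for $n=1$. Then the derivatives of $F$ of order at most $n-1$ in $s$ lie in $\mathcal X$. Equation \eqref{ode} is a damped ordinary differential equation in $t$. Differentiating it and inducting on the total order, we find that the same derivatives of $\sigma$ lie in $\mathcal X$. Since $\p_s^2w=\p_t\sigma$, the supposition holds for $n+1$.

Thus all derivatives of $w$ and $\sigma$ belong to $\mathcal X$. By the Sobolev inequality in $t$, they are bounded in $L^2_{\rm loc}$ uniformly in time. The remaining derivatives $\p_c^l\vartheta$ were bounded in Step 1.
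\end{proof}

\section{Estimate of the three dimensional perturbation}\label{s5}
Fix $k\ge3$ and put $\kappa=1/(8k)$. In this section $\eps$ is small in terms of $k$, and constants do not depend on $\eps$.

\subsection{The reference solution}
Take $h=(\eps\xi(x_2),0)$, $w_0=0$ and $\theta_0=\eps(A+\cos x_1)$. The solution of \eqref{red} has the form
\[
\theta=\eps\big(A+a(t,x_2)\cos x_1\big),\qquad w=\eps g(t,x_2)\sin x_1,
\]
where, with $y=x_2$,
\begin{equation}\label{ag}
\p_ta=\eps\xi g,\qquad \p_tg-\p_y^2g+g=-\eps\xi a,\qquad (a,g)|_{t=0}=(1,0).
\end{equation}
Lemma \ref{l-res} in the appendix gives $|a|\le A_0$ for an absolute constant $A_0$. We set $A=A_0+1$ and denote the fields \eqref{ansatz} by $(u_*,b_*)$. Then $b_*^3\ge\eps$.

\begin{lemma}\label{l-ref}
The solution $(u_*,b_*)$ satisfies \eqref{lim2}. For all $t\ge0$,
\begin{equation}\label{ref}
\|b_*\|_{L^\infty}+\|b_*\cdot\na b_*\|_{L^\infty}+\|u_*\|_{W^{2,\infty}}\lesssim\eps,\qquad
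\|(u_*,b_*)\|_{W^{k+1,\infty}}\lesssim\eps e^{\kappa t}.
\end{equation}
\end{lemma}

\begin{proof}
The maximum principle in \eqref{ag} gives $|g|\lesssim\eps$. The function $\p_tg$ solves the same equation with source $-\eps^2\xi^2g$ and initial value $-\eps\xi$. Hence $|\p_tg|\lesssim\eps$, and then $|\p_y^2g|\lesssim\eps$. Since $b_*\cdot\na b_*=-\eps^2\xi a\sin x_1\,e_3$, the first bound follows.

In the $H^{k+3}(\T^2)$ energy estimate for \eqref{red}, the leading coupling terms cancel and the commutators have coefficients of size $\eps$. Therefore $\|(w,\theta)\|_{H^{k+3}}\lesssim\eps e^{C\eps t}$. This gives the second bound.

Finally, $\theta_\infty=\eps(A+\mathbf 1_{\{\xi=0\}}\cos x_1)$ satisfies $Z\theta_\infty=0$. Apply Proposition \ref{p-decay} with $\phi=\chi(x_2)\xi(x_2)^{-1}\sin x_1$, where $\chi\in C_c^\infty(0,\pi)$. We get
\[
\limsup_{t\to\infty}E(t)\lesssim\|1-\chi\|_{L^2(0,\pi)}^2,
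\]
and the right side can be made arbitrarily small.
\end{proof}

\subsection{Estimate of the induction equation}
We use the weighted norms
\[
\|f\|_{\mu,j}=\|e^{\mu t}f\|_{L^2(0,\infty;H^j(\T^3))},\qquad |f|_{\mu,j}=\|e^{\mu t}f\|_{L^\infty(0,\infty;H^j(\T^3))}.
\]
For $0\le j\le k$ let $\mu_j=\frac34-2j\kappa$. Let $\nu_0=\mu_0-\kappa$, and $\nu_j=\mu_j$ for $j\ge1$. All these numbers lie in $[\frac12,\frac34]$, and
\begin{equation}\label{weights}
\nu_0+\kappa=\mu_0,\qquad \nu_j+\kappa\le\nu_{j-1}\le\mu_{j-1}\quad(1\le j\le k).
\end{equation}
Define
\[
\NN(v)=\sum_{j=0}^k\big(|v|_{\mu_j,j}+\|v\|_{\mu_j,j+1}\big).
\]
For $u=u_*+v$ and $b=b_*+\beta$, the induction equation becomes
\begin{equation}\label{beta}
\p_t\beta+[u_*+v,\beta]=[b_*,v].
\end{equation}

\begin{lemma}\label{l-ind}
Let $\diver v=0$ and $\NN(v)\le R$. Then \eqref{beta} has a unique solution with $|\beta|_{1/2,0}<\infty$. It is divergence free, and
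\begin{equation}\label{beta-est}
\sum_{j=0}^k\big(|\beta|_{\nu_j,j}+\|\beta\|_{\nu_j,j}\big)\le C_R\eps .
\end{equation}
\end{lemma}

\begin{proof}
We first solve \eqref{beta} on $[0,t_1]$ with $\beta(t_1)=0$, and extend $\beta$ by zero. Its divergence is transported by $u_*+v$, so it vanishes. By \eqref{ref} and the Sobolev product estimates, for $0\le j\le k$,
\[
-\frac{\mathrm d}{\mathrm dt}\|\beta\|_{H^j}\le C\big(\eps+\|v\|_{H^{k+1}}\big)\|\beta\|_{H^j}+C\eps f_j,
\]
where
\[
f_j=\|v\|_{H^{j+1}}+e^{\kappa t}\big(\|v\|_{H^j}+\|\beta\|_{H^{j-1}}\big).
\]
The last term is absent when $j=0$. We have $\int_0^\infty\|v\|_{H^{k+1}}\dd t\le R$, and we may assume $C\eps\le\frac14$. Gronwall's inequality gives
\[
\|\beta(t)\|_{H^j}\le C_R\eps\int_t^\infty e^{(s-t)/4}f_j(s)\dd s .
\]
Since $\nu_j\ge\frac12$, Young's convolution inequality yields
\[
|\beta|_{\nu_j,j}+\|\beta\|_{\nu_j,j}\le C_R\eps\|e^{\nu_jt}f_j\|_{L^2(0,\infty)} .
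\]
By \eqref{weights}, the last norm is at most $2R+\|\beta\|_{\nu_{j-1},j-1}$, and at most $2R$ if $j=0$. Induction on $j$ proves \eqref{beta-est}, uniformly in $t_1$. A weak limit as $t_1\to\infty$ is the required solution.

The difference $\beta'$ of two solutions satisfies $\|\beta'(t)\|\le C_Re^{(s-t)/4}\|\beta'(s)\|$ for $s>t$. Letting $s\to\infty$ gives uniqueness.
\end{proof}

\subsection{Estimate of the Lorentz force}
With $\beta$ given by Lemma \ref{l-ind}, set
\[
\mathcal F(v)=\diver\big(b_*\otimes\beta+\beta\otimes b_*+\beta\otimes\beta-u_*\otimes v-v\otimes u_*\big).
\]

\begin{proposition}\label{p-force}
If $\diver v=0$ and $\NN(v)\le R$, then $\|\mathcal F(v)\|_{\mu_j,j-1}\le C_R\eps$ for $0\le j\le k$.
\end{proposition}

\begin{proof}
Since $H^k$ is an algebra,
\[
\|\beta\otimes\beta\|_{1,k}\lesssim|\beta|_{1/2,k}\|\beta\|_{1/2,k}\le C_R\eps^2 .
\]
By \eqref{ref} and \eqref{weights}, $\|u_*\otimes v\|_{\mu_j,j}\lesssim\eps R$ for all $j$. For $j\ge1$ we also have
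\[
\|b_*\otimes\beta\|_{\mu_j,j}\lesssim\eps\|\beta\|_{\nu_j,j}+\eps\|\beta\|_{\nu_j+\kappa,j-1}\le C_R\eps^2 .
\]
It remains to bound $\mathcal L\beta:=\diver(b_*\otimes\beta+\beta\otimes b_*)$ when $j=0$. Here \eqref{beta-est} is not enough, because $\nu_0<\mu_0$.

Let $Y$ be the decaying solution of
\[
\p_tY+[u_*,Y]=v,
\]
constructed as in Lemma \ref{l-ind}. It is divergence free. Its $H^1$ estimate uses only the uniform bound for $\|u_*\|_{W^{2,\infty}}$, so no weight is lost:
\begin{equation}\label{Y}
|Y|_{\mu_0,1}+\|Y\|_{\mu_0,1}\lesssim\|v\|_{\mu_0,1}\le R .
\end{equation}
Put $\beta_1=[b_*,Y]$ and $\beta_2=\beta-\beta_1$. By \eqref{ref} and \eqref{Y}, $|\beta_1|_{\nu_0,0}<\infty$. Since $\p_tb_*+[u_*,b_*]=0$, the Jacobi identity gives $\p_t\beta_1+[u_*,\beta_1]=[b_*,v]$. Subtracting this from \eqref{beta}, we find
\[
\p_t\beta_2+[u_*,\beta_2]=[\beta,v].
\]
The right side is quadratic. The $L^2$ estimate from $t=\infty$ therefore gives
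\[
\|\beta_2\|_{\mu_0,0}\lesssim\|[\beta,v]\|_{\mu_0,0}\lesssim|\beta|_{1/2,k}\|v\|_{1/2,k}\le C_R\eps .
\]
Hence $\|\mathcal L\beta_2\|_{\mu_0,-1}\le C_R\eps^2$.

For $\beta_1$, write $Z_*=b_*\cdot\na$. The derivation $\beta_1\cdot\na$ is the commutator of $Z_*$ and $Y\cdot\na$. Thus
\[
Z_*\beta_1=Z_*^2Y-Z_*(Y\cdot\na b_*),\qquad
\beta_1\cdot\na b_*=Z_*(Y\cdot\na b_*)-Y\cdot\na(Z_*b_*).
\]
We add these identities and use $\diver b_*=\diver Y=0$:
\[
\mathcal L\beta_1=\p_i\big(b_*^i\,Z_*Y-Y^iZ_*b_*\big).
\]
By the first bound in \eqref{ref}, $\|\mathcal L\beta_1\|_{H^{-1}}\lesssim\eps\|Y\|_{H^1}$. Together with \eqref{Y}, this finishes the proof.
\end{proof}

\section{Proof of the main theorems}\label{s6}

\subsection{Translation-invariant solutions}
\begin{proof}[Proof of Theorem \ref{th1}]
The linear system \eqref{red} has a global smooth solution, since its $H^k$ energies grow at most exponentially. It preserves the mean of $w$. Then \eqref{ansatz} solves \eqref{MHD}, and smooth solutions of \eqref{MHD} are unique by the $L^2$ estimate for differences.

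Apply Proposition \ref{p-decay} with the function $\phi_\delta$ of Lemma \ref{l-corr} and $\delta=t^{-1/2}$. For large $t$,
\begin{equation}\label{final}
tE(t)+\|\na W(t)\|^2\lesssim t^{1/2}\log^2t .
\end{equation}
This gives the rate in (i). The local convergence in $C^\infty$ follows by interpolation with Proposition \ref{p-loc}.

Since $Z\theta_\infty=0$, we have $\diver(b_\infty\otimes b_\infty)=(\na\Pi,0)$. Moreover,
\[
\curl(h,\theta)=\na\theta\times e_3+\Delta\psi\,e_3 .
\]
So (ii) follows from Lemma \ref{l-BV}. For (iii), apply Lemma \ref{l-low} in a flow box around an interior point of $e$, and insert \eqref{final} into \eqref{low}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take $\psi=\eps\sin2x_1\sin2x_2$. Since $h\cdot\na h=\frac12\na|h|^2-\Delta\psi\na\psi$ and $\Delta\psi=-8\psi$, the field $h$ is an equilibrium with $\Pi=\frac12|h|^2+4\psi^2$. The graph $\Sigma$ is the square grid of side $\pi/2$, and all its vertices have the same $\lambda_i$. Hence the trace of $\theta_\infty$ from inside a cell is the mean of $\theta_0$ over the four corners.

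For $\theta_0=1+\eps\cos x_1$, this mean is $1+\eps/2$ in the cells where $\cos x_1>0$ and $1-\eps/2$ in the others. This proves (i).

For (ii), choose a smooth function $\sigma$ on $[0,\pi/2]$ which equals $2$ near $0$ and satisfies $\sigma(x)+\sigma(\pi/2-x)=2$. Extend it by $\sigma(-x)=\sigma(x)$ and $\sigma(x+\pi)=-\sigma(x)$. The extension is smooth and periodic. Set
\[
\theta_0=\Big(\sigma(x_1)+\frac12\cos2x_1\Big)\sqrt{1+8\psi^2}.
\]
The zeros of $h$ have $x_1\in\frac\pi4\mathbb Z$. There the first factor takes the values $\frac52,-\frac12,-\frac32,\pm1$, so $b_0$ has no zeros.

The reflection of $x_1$ about the center of a cell preserves each field line in the cell and the measure $\mathrm d\tau$. The even part of the first factor under this reflection is $\operatorname{sgn}\cos x_1$. Therefore
\[
\theta_\infty=\operatorname{sgn}(\cos x_1)\sqrt{1+8\psi^2},\qquad \Pi-\frac12|b_\infty|^2=-\frac12 .
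\]
Thus $b_\infty$ is force-free, and its third component jumps by $2$ across $x_1=\pm\pi/2$.
\end{proof}

\subsection{Solutions without symmetry}
\begin{proof}[Proof of Theorem \ref{th2}]
By the energy identity, $\|U(t)\|_{H^1}$ is arbitrarily small at suitable times. The classical small data theory on $\T^3$ then shows that $U$ decays in $H^k$ at every exponential rate less than one. With the $H^k$ energy estimate, this gives $\NN(U)<\infty$. From now on constants may depend on $U$.

We look for $u=u_*+v$ and $b=b_*+\beta$, where $v=U+z$, $z(0)=0$, and $\beta$ is given by Lemma \ref{l-ind}. Let $\mathbb P$ be the Leray projection. The momentum equation holds if $z$ is a fixed point of the map $z\mapsto\tilde z$ defined by
\begin{equation}\label{fix}
\p_t\tilde z-\Delta\tilde z+\mathbb P\diver(U\otimes\tilde z+\tilde z\otimes U)=\mathbb Pf,\qquad \tilde z(0)=0,
\end{equation}
where $f=\mathcal F(U+z)-\diver(z\otimes z)$.

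The solution $\tilde z$ has zero mean, so $\|\na\tilde z\|_{H^j}\ge\|\tilde z\|_{H^j}$. For $0\le j\le k$,
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|\tilde z\|_{H^j}^2+\frac78\|\na\tilde z\|_{H^j}^2\le C\|U\|_{H^k}^2\|\tilde z\|_{H^j}^2+C\|f\|_{H^{j-1}}^2 .
\]
Since $\mu_j\le\frac34$ and $\|U\|_{H^k}^2$ is integrable, Gronwall's inequality gives $\NN(\tilde z)\lesssim\sum_j\|f\|_{\mu_j,j-1}$. We have $\|z\otimes z\|_{1,k}\lesssim\NN(z)^2$. By Proposition \ref{p-force} with $R=\NN(U)+1$,
\[
\NN(\tilde z)\le C_1\big(\eps+\NN(z)^2\big)\qquad\text{whenever }\NN(z)\le1 .
\]
Let $\mathcal K$ be the set of divergence free, mean-zero $z$ with $\NN(z)\le2C_1\eps$. For small $\eps$, the map sends $\mathcal K$ into itself.

The set $\mathcal K$ is closed and convex in $L^2((0,\infty)\times\T^3)$. Equation \eqref{fix} bounds $\p_t\tilde z$ in $L^2(0,\infty;H^{k-1})$. By the Aubin--Lions lemma and the uniform exponential decay, the image of $\mathcal K$ is relatively compact.

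To check continuity, let $z_n\to z$ in $\mathcal K$. The corresponding $\beta_n$ satisfy \eqref{beta-est}, and \eqref{beta} bounds their time derivatives on finite intervals. Along a subsequence, $\beta_n$ and $\tilde z_n$ converge strongly in $L^2$, so we can pass to the limit in \eqref{beta} and \eqref{fix}. Both problems have unique solutions, and hence $\tilde z_n\to\tilde z$. Schauder's theorem now provides a fixed point.

The resulting pair $(u,b)$ solves \eqref{MHD}, with $u(0)=u_0$ and $\|b(0)\|_{H^k}\lesssim\eps$. It is continuous in time with values in $H^k$, by the standard theory of the heat and transport equations. Moreover,
\[
\|u(t)-u_*(t)\|_{H^k}+\|b(t)-b_*(t)\|_{H^k}\lesssim e^{-t/2}.
\]
So \eqref{lim2} follows from Lemma \ref{l-ref}. The limit is piecewise smooth, and it is an equilibrium because $Z\theta_\infty=0$.

Finally, $b_*^3\ge\eps$, so $b(t)$ has no zeros for large $t$. If $X$ is the flow of $u$, then $b(t,X)=(\na X)b_0$. Hence $b_0$ has no zeros either.
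\end{proof}

\section{The line-tied case}\label{s7}
\begin{proof}[Proof of Theorem \ref{th3}]
\textbf{Global existence.}
System \eqref{red} is equivalent to
\[
\p_tw-\Delta w=Z\theta_0+\int_0^tZ^2w\dd s,\qquad w|_{\p\Omega}=0 .
\]
The data are compactly supported, so the compatibility conditions hold to every order. After subtracting a Taylor polynomial in time, we may work with vanishing initial traces in a parabolic Sobolev space of any given order, with weight $e^{-Kt}$. There the integral is a perturbation of the heat operator of relative size $O(1/K)$. Taking $K$ large gives a global smooth solution.

\medskip\noindent\textbf{The corrector.}
Since $Z\Phi>0$, the field $h$ has no zeros and the transit times of its lines are bounded. Let $d$ now be the distance from $\psi$ to the critical values of $\psi|_{\p\Omega}$. The set $\{d>0\}$ is a finite union of strips. Each strip is foliated by arcs $\Gamma_c$ which meet the wall transversally, at an entry point $x_-(c)$ and an exit point $x_+(c)$. The Morse condition gives $|x_\pm'(c)|\lesssim d^{-1/2}$.

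Let $\varphi_\tau$ be the flow of a smooth extension of $h$, and write a point of the strip as $x=\varphi_{\tau(x)}(x_-(\psi(x)))$. Apply $\Phi$ to this identity and to $x_+(c)=\varphi_{T(c)}(x_-(c))$, and differentiate. Since $Z\Phi\gtrsim1$, we get
\[
|\na\tau|+|T'|\lesssim d^{-1/2}.
\]
It follows that the average $m(c)$ of $\theta_0$ over $\Gamma_c$ satisfies $T|m'|\lesssim d^{-1/2}$. On arcs which meet $\operatorname{supp}\theta_0$ we have $T\gtrsim1$, and on the others $m=0$. Hence $m'$ is integrable. Each strip has finite perimeter, so $\theta_\infty\in BV(\Omega)$.

Define
\[
\zeta(x)=\int_0^{\tau(x)}\big(\theta_0(\varphi_s(x_-(c)))-m(c)\big)\dd s,\qquad c=\psi(x).
\]
This function solves \eqref{corr} and vanishes at both ends of $\Gamma_c$. The bounds above give $|\zeta|\lesssim1$ and $|\na\zeta|\lesssim d^{-1/2}$. Take $\chi_\delta$ as in Lemma \ref{l-corr}. Then $\phi_\delta=\chi_\delta(\psi)\zeta$ is smooth on $\overline\Omega$ and vanishes on the wall. Since $\{d<2\delta\}$ has area $O(\delta)$,
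\[
\|\theta_0-\theta_\infty-Z\phi_\delta\|^2\lesssim\delta,\qquad\|\na\phi_\delta\|^2\lesssim\delta^{-1}.
\]
The smooth functions $\chi_\delta(\psi)\theta_\infty$ are annihilated by $Z$ and converge to $\theta_\infty$ in $L^2$. So $Z\theta_\infty=0$, and $b_\infty$ is an equilibrium. Proposition \ref{p-decay} with $\delta=t^{-1/2}$ gives
\begin{equation}\label{final2}
tE(t)+\|\na W(t)\|^2\lesssim t^{1/2},
\end{equation}
which proves the upper bound.

\medskip\noindent\textbf{The jump.}
At a bald point $P$, the function $\psi|_{\p\Omega}$ has a strict local extremum, say a maximum with value $c_0$. For $c$ slightly less than $c_0$, the level line is cut by the wall near $P$. It forms two arcs, which converge to $\Gamma_1$ and $\Gamma_2$. For $c$ slightly greater than $c_0$, it misses the wall near $P$ and forms one arc, which converges to $\Gamma_1\cup\{P\}\cup\Gamma_2$. The two traces of $\theta_\infty$ on $\Gamma_i$ are therefore
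\[
m_i\qquad\text{and}\qquad\frac{T_1m_1+T_2m_2}{T_1+T_2}.
\]
They differ exactly when $m_1\ne m_2$. The lower bounds then follow from Lemma \ref{l-low} and \eqref{final2}.
\end{proof}

\begin{remark}
For $h=e_1$, breaking the symmetry cannot lower the energy of the limit. Let $X$ be a volume-preserving diffeomorphism of $\overline\Omega\times\T$, isotopic to the identity with the wall fixed. Then $\|X_*b_0\|^2=\|b_0\cdot\na X\|^2$. Along a field line of $b_0$, the integral of $b_0\cdot\na X$ is determined by the endpoints and equals $T(\Gamma)b_\infty$. The Cauchy--Schwarz inequality on each line gives $\|X_*b_0\|\ge\|b_\infty\|$. Equality forces $X$ to map almost every line to a straight segment at constant speed, and then $X_*b_0=b_\infty$ almost everywhere. So the solution approaches the infimum of the energy over all three dimensional deformations. If $m_1\ne m_2$, no smooth field in the class attains it.
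\end{remark}

\appendix
\section{A uniform bound for the reference field}\label{app}

\begin{lemma}\label{l-res}
There are absolute constants $\eps_0,A_0>0$ such that, for $0<\eps\le\eps_0$, the solution of \eqref{ag} satisfies $|a(t,y)|\le A_0$ for all $t\ge0$ and $y\in\T$.
\end{lemma}

\begin{proof}
Let $\hat a,\hat g$ be the Laplace transforms in time, defined for large $\operatorname{Re}\lambda$. Put
\[
V=\eps|\lambda|^{-1/2}\xi,\qquad\omega=|\lambda|/\lambda,\qquad G=-|\lambda|^{1/2}\hat g .
\]
Then \eqref{ag} becomes
\begin{equation}\label{res}
(1+\lambda-\p_y^2+\omega V^2)G=\omega V,\qquad\lambda\hat a=1-VG .
\end{equation}
We shall show that, for $\lambda\ne0$ with $|\arg\lambda|\le2\pi/3$, the operator in \eqref{res} is invertible and
\begin{equation}\label{M}
M:=\|VG\|_{L^\infty}\le C .
\end{equation}
Since $\omega V^2=\eps^2\xi^2/\lambda$, it follows that $\hat a$ extends holomorphically to this sector, with $\|\hat a\|_{L^\infty}\le C/|\lambda|$. We then invert the transform along the rays $\arg\lambda=\pm2\pi/3$, $|\lambda|\ge1/t$, joined by the arc $|\lambda|=1/t$ in the sector. This gives the lemma.

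If $|\lambda|\ge\frac14$, then $V\le2\eps$, and $(1+\lambda-\p_y^2)^{-1}$ is uniformly bounded on $L^\infty$. A Neumann series gives invertibility and \eqref{M}.

Let $|\lambda|\le\frac14$. The numbers $1$, $1+\lambda$ and $\omega$ lie in an angle of opening at most $\frac{2\pi}3+\arcsin\frac14<\pi$. Hence the sesquilinear form $\mathcal B$ of the operator satisfies
\begin{equation}\label{coer}
|\mathcal B(f,f)|\gtrsim\|f\|_V^2:=\|f\|_{H^1}^2+\|Vf\|^2 .
\end{equation}
So the operator is invertible and $\|G\|_V\lesssim1$. This proves \eqref{M} when $\eps|\lambda|^{-1/2}$ is bounded, and we may assume that this number is large.

Choose $y_0\in(0,\pi)$ with $|VG|(y_0)=M$. By the symmetry $y\mapsto\pi-y$ we may take $y_0\le\pi/2$. Let $\ell(y)=\sin^2y$, so that $V'/V=\cos y/\ell$ on $(0,\pi)$. Let $K$ be a large absolute constant.

\medskip\noindent\textbf{Case 1: $V(y_0)\ell(y_0)\ge K$.}
Put $V_0=V(y_0)\ge K$ and $s=V_0(y-y_0)$. For $|s|\le K/2$ we have $|y-y_0|\le\ell(y_0)/2$, and hence $\ell(y)\ge\ell(y_0)/4$. It follows that $|\log(V/V_0)|\le4|s|/K$. On this interval, $f(s)=V_0G(y)$ satisfies $|f|\lesssim M$ and, by \eqref{res},
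\[
|-f''+\omega f|\lesssim1+\frac{1+|s|}KM .
\]
In particular $|f'|\lesssim1+M$. Multiply $f$ by a cut-off which equals $1$ for $|s|\le K/4$ and vanishes for $|s|\ge K/2$. Then use the fundamental solution $e^{-\sqrt\omega|s|}/(2\sqrt\omega)$, for which $\operatorname{Re}\sqrt\omega\ge\frac12$. We obtain
\[
M=|f(0)|\le C+CM/K .
\]
We fix $K\ge2C$, and \eqref{M} follows.

\medskip\noindent\textbf{Case 2: $V(y_0)\ell(y_0)<K$.}
The function $V\ell$ increases on $(0,\pi/2]$. Since $\eps|\lambda|^{-1/2}$ is large, $V\ell=K$ at some point $y_*\in(y_0,\pi/4]$. Write $\ell_*=\ell(y_*)$ and $V_*=V(y_*)=K/\ell_*$. For $0<y\le y_*$, put $r=(y_*-y)/\ell_*$. For such $y$ and any $f\in H^1(\T)$,
\begin{equation}\label{pt}
V(y)\le V_*e^{-r/2},\qquad |f(y)|\lesssim\ell_*^{1/2}(1+r)^{1/2}\|f\|_V .
\end{equation}
The first bound holds because $V'/V\ge1/(2\ell_*)$ on $(0,y_*]$. For the second, $V\ge V_*$ on $[y_*,y_*+\ell_*]$ gives $|f(y_*)|^2\lesssim\ell_*\|f\|_V^2$, and we then integrate $f'$ from $y$ to $y_*$. The corresponding bounds hold on $[\pi-y_*,\pi)$.

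We compare $G$ with $G_0=1/\max(V,V_*)$. By \eqref{res},
\[
\mathcal B(G-G_0,f)=\omega\int V(1-VG_0)\bar f\dd y-(1+\lambda)\int G_0\bar f\dd y-\int G_0'\bar f'\dd y .
\]
The first integrand vanishes outside $(0,y_*)\cup(\pi-y_*,\pi)$, and $0\le1-VG_0\le1$. By \eqref{pt}, the first integral is $O(\ell_*^{1/2}\|f\|_V)$. The second is $O(\ell_*\|f\|_V)$.

For the third, $G_0'$ vanishes outside $[y_*,\pi-y_*]$, and on this interval $|G_0'|\le1/(V\ell)\le1/K$. The total variation of $G_0$ is at most $2/V_*$. Hence $\|G_0'\|^2\lesssim\ell_*$.

Taking $f=G-G_0$ and using \eqref{coer}, we get $\|G-G_0\|_V\lesssim\ell_*^{1/2}$. Finally, \eqref{pt} at $y=y_0$ gives
\[
M\le1+V(y_0)|(G-G_0)(y_0)|\le1+CKe^{-r/2}(1+r)^{1/2}\le C .
\]
This proves \eqref{M}.
\end{proof}

\end{document}
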